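\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\adj}{\mathrm{adj.}}

\begin{document}

\title[Quasilinear Klein--Gordon flows with bound states]{Global solutions for quasilinear Klein--Gordon and Euler--Poisson flows with bound states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove small data global existence for Hamiltonian quasilinear flows of Klein--Gordon type in three space dimensions, with quadratic nonlinearities, on large nontrapping backgrounds. The linearized energy is assumed positive, and there is no other spectral hypothesis. Any number of internal modes is allowed, and no Fermi golden rule is needed. For Lagrangian equations this extends the theorem of Klainerman and Shatah to large potentials. It also extends Guo's theorem on irrotational Euler--Poisson flows to nonconstant ion densities, which in the isothermal case can be arbitrary positive Schwartz perturbations of a constant.
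\end{abstract}

\maketitle

\section{Introduction}

This article is concerned with the following question: can a small solution to a quasilinear dispersive equation become singular when part of it is held in place by bound states? We have two examples in mind. The first is the Klein--Gordon equation
\begin{equation}\label{model}
u_{tt}-\Delta u+u+W(x)u=F(x,u,\partial u,\partial^2u),\qquad x\in\R^3,
\end{equation}
with a large potential and a quadratic nonlinearity. The second is the Euler--Poisson system for an electron fluid in a nonuniform ion background. There the plasma frequency depends on $x$, and a depression in the density acts as a potential well.

For constant coefficients, small localized solutions to \eqref{model} are global by the theorem of Klainerman \cite{Kl} and Shatah \cite{Sh}. Guo \cite{Guo} proved the corresponding result for neutral irrotational Euler--Poisson flows with constant ion density. Neutrality was removed in \cite{GMP}, and lower dimensions were treated in \cite{IP}, \cite{LW}, \cite{GHZ}. All these proofs control the high Sobolev norms through the decay of the solution in time. For large nonconstant ion densities, the global smooth results we know of rely on a damping term; see for instance \cite{GS}.

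When bound states are present, linear waves do not decay. Soffer and Weinstein \cite{SW} showed that a cubic nonlinearity slowly damps a single internal mode, provided the Fermi golden rule holds. Bambusi and Cuccagna \cite{BC} treated several modes under genericity assumptions. L\'eger and Pusateri \cite{LP1}, \cite{LP2} reached the nonlinearity $u^2$, for a generic potential with one internal mode satisfying the golden rule. See \cite{CDKP} for recent work in one dimension. These equations are semilinear, so global existence follows from energy conservation and the issue is the asymptotic behavior. For a quasilinear equation the energy does not give global existence. Neither does the decay produced by the golden rule, which is at best $t^{-1/2}$, close the usual energy estimates.

Our main result is that for Hamiltonian equations no decay in time is needed. If the linearized energy is positive and the rays of the background are not trapped, then small solutions are global and remain small in a high regularity norm. To our knowledge this is the first global result for quadratic quasilinear equations of this type with bound states, and the first for undamped Euler--Poisson flows in $\R^3$ near a large nonconstant equilibrium. We do not prove decay in time. It is false in this generality, since linear equations with bound states satisfy our hypotheses.

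The proof treats the bounded region as an antenna which may radiate forever. Energy conservation and dispersion show that the emitted field decays in space faster than $|x|^{-1/2}$, uniformly in time. Its square is then integrable along light rays. The field itself oscillates along them, because massive waves travel slower than light. This gives local energy decay for high frequency waves on the perturbed background. We convert that $L^2_t$ bound into an $L^\infty_t$ bound, losing a fixed number of derivatives. The loss is recovered because the error in the linearization is quadratic in the high frequencies.

Several tools are borrowed. We use Shatah's normal form \cite{Sh}, Bony's paralinearization \cite{Bo}, Doi's escape function \cite{Doi} and Taylor's decoupling \cite{Ta}. Correcting a quadratic form rather than the unknown is the modified energy method of \cite{HITW}. That high frequency local energy decay needs only nontrapping is known for scalar waves from \cite{MST}. Combining local energy bounds with free dispersive estimates goes back to \cite{RS}. Our use of a slowly varying weight resembles the proofs of off-diagonal decay for inverse matrices, as in \cite{Ja}.

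\section{Notation and setup}

\subsection{Notations}
We write $\la x\ra=(1+|x|^2)^{1/2}$, $D=-i\nabla$ and $f=\int e^{ix\eta}\hat f(\eta)\,d\eta$. The rotations $\Omega=\{x_i\partial_j-x_j\partial_i\}$ act componentwise. We set
\[
\|f\|_{W^{k,p}_s}=\sum_{|\alpha|\le k}\|\la x\ra^s\partial^\alpha f\|_{L^p},\qquad
\|f\|_{\cZ^K}=\sum_{|\alpha|\le2}\|\Omega^\alpha f\|_{H^{K-|\alpha|}}.
\]
Fix a smooth radial function $0\le\varphi\le1$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Let $P_{\le\mu}=\varphi(D/\mu)$, $P_{>\mu}=1-P_{\le\mu}$ and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$. A \emph{Mikhlin multiplier} is one whose symbol satisfies $|\partial^\alpha m|\lesssim_\alpha|\xi|^{-|\alpha|}$ for all $\alpha$. We write $X+\adj$ for $X+X^*$, where $X$ is the whole preceding sum. Finally,
\[
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad \Pi_\pm=\tfrac12(I\mp iJ),\qquad \cA=\la D\ra J,\qquad S(t)=e^{t\cA}.
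\]
The $\Pi_\pm$ are orthogonal projections of rank one, and $\cA\Pi_\pm=\pm i\la D\ra\Pi_\pm$.

\subsection{The Hamiltonian}
Both of our examples are equations for $w:\R\times\R^3\to\R^2$ of the form
\begin{equation}\label{ham}
w_t=\cA M(D)^*H_U(x,U),\qquad U=M(D)w\in\R^d,
\end{equation}
with conserved energy $\int H(x,U)\,dx$. Here $M$ is a $d\times2$ Mikhlin multiplier with
\[
M(-\xi)=\overline{M(\xi)},\qquad M^*M=I.
\]
We assume that for $|\xi|\ge1$ it differs by a symbol of order $-1$ from a smooth symbol $M_0$ which is homogeneous of degree zero. The density $H$ is real and smooth for $x\in\R^3$ and $U$ in a ball around $0$, with $H(x,0)=0$ and $H_U(x,0)=0$. We make three assumptions.

\smallskip
$(i)$ \emph{Asymptotic flatness.} There is a smooth function $H_\infty(U)=\frac12|U|^2+O(|U|^3)$ such that $H-H_\infty$ and all its derivatives decay faster than any power of $|x|$, uniformly in $U$.

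\smallskip
$(ii)$ \emph{Positive energy.} We have $\int H_{UU}(x,0)Mw\cdot Mw\,dx\gtrsim\|w\|_{L^2}^2$.

\smallskip
Testing $(ii)$ on wave packets shows that the Hermitian matrix
\[
\Sigma(x,\xi)=M_0(\xi)^*H_{UU}(x,0)M_0(\xi)
\]
is uniformly positive. Hence $|\xi|J\Sigma$ has two eigenvalues $i\tau_\pm(x,\xi)$ with $\pm\tau_\pm\approx|\xi|$. The functions $\tau_\pm\mp|\xi|$ decay rapidly in $x$.

\smallskip
$(iii)$ \emph{Nontrapping.} Along each trajectory of the Hamilton flows of $\tau_+$ and $\tau_-$ in $\{\xi\ne0\}$ we have $|x(t)|\to\infty$ as $|t|\to\infty$.

\smallskip
With $\Phi=H_U-U$ and $\cD=\cA M(D)^*$, the equation becomes
\begin{equation}\label{eq}
(\partial_t-\cA)w=\cN:=\cD\,\Phi(x,U).
\end{equation}
We split
\[
\Phi(x,U)=\Phi_2(U,U)+\Phi_3(x,U).
\]
Here $\Phi_2$ is a symmetric bilinear map with constant coefficients. The remainder $\Phi_3$ is the sum of an $x$-independent function which is $O(|U|^3)$ and of a function which decays rapidly in $x$ and vanishes at $U=0$. A prime on $\Phi$ or $\Phi_3$ denotes the derivative in $U$. The matrices $\Phi'$ and $\Phi_2(U,\cdot)$ are symmetric.

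\subsection{Standard facts}
Mikhlin multipliers are bounded on $W^{k,p}_s$ when
\begin{equation}\label{Ap}
1<p<\infty,\qquad 0\le s<3(1-1/p);
\end{equation}
see \cite[Ch.~V]{St}. The free flow satisfies the dispersive estimate \cite{Br}
\begin{equation}\label{disp}
\|S(t)f\|_{L^q}\lesssim\la t\ra^{-3(\frac12-\frac1q)}\|f\|_{W^{4,q'}},\qquad 2\le q<\infty.
\end{equation}
For $q=10$ the rate is $\la t\ra^{-6/5}$, which is integrable. Sobolev embedding on spheres and integration in $r$ give
\begin{equation}\label{radial}
\|\la x\ra f\|_{L^\infty}\lesssim\|f\|_{\cZ^4}.
\end{equation}

We also use the usual local theory. There is $\delta_0>0$ such that data in $\cZ^K$, $K\ge10$, with $\|w(0)\|_{W^{3,10}}\le\delta_0$ generate a unique local solution. It is continuous in $\cZ^K$, conserves the energy, and extends for as long as $\|w\|_{W^{3,10}}\le\delta_0$. In our two examples this is the classical theory of symmetric hyperbolic systems. In general, \eqref{ham} is a first order system with symmetrizer $M_0^*H_{UU}(x,U)M_0$, and the energy method of \cite[Ch.~7]{Me} applies; the low frequency part of $M$ maps $L^2$ into every $H^s$ and is harmless. The functions $\Omega w$ and $\Omega^2w$ solve the linearized equation with sources in $H^{K-1}$, respectively $H^{K-2}$.

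\section{The main result}

\begin{theorem}\label{main}
Assume $(i)$, $(ii)$, $(iii)$, and let $N$ be a sufficiently large multiple of $5$. There are $\epsilon_0,c>0$ such that if
\[
\|w(0)\|_{\cZ^{2N}}\le\epsilon\le\epsilon_0,
\]
then the solution to \eqref{ham} is global, $w\in C(\R;\cZ^{2N})$. Uniformly in $t$ it satisfies
\begin{equation}\label{mainbd}
\|w\|_{L^2}\lesssim\epsilon,\qquad
\|w\|_{W^{N,10}}+\|\la x\ra^{\frac35}w\|_{L^\infty}+\|\la x\ra^{\frac{11}{20}}U\|_{L^\infty}\lesssim\epsilon^c .
\end{equation}
\end{theorem}

Nothing is assumed about the eigenvalues of the linearized flow, embedded or not, or about resonances at the threshold. The data need two angular derivatives but no spatial weights.

\subsection{The Klein--Gordon equation}
Let $L(x,u,\nabla u,u_t)$ be a smooth Lagrangian which converges rapidly, in the sense of $(i)$, to an $x$-independent one. Suppose that
\[
L=\tfrac12\big(m(x)u_t^2-g^{jk}(x)\partial_ju\,\partial_ku-(1+W(x))u^2\big)+O(|(u,\partial u)|^3),
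\]
where $m$ and $g$ are positive, and $m-1$, $g-I$, $W$ are Schwartz functions. There is no restriction on the cubic terms in $L$.

\begin{theorem}\label{KG}
Assume that the spectrum of $-\partial_jg^{jk}\partial_k+1+W$ is contained in $(0,\infty)$, and that the Hamilton flow of $m^{-1}g^{jk}\xi_j\xi_k$ is nontrapping. If $\|(u,\partial u)(0)\|_{\cZ^{2N}}=\epsilon$ is small enough, then the solution to the Euler--Lagrange equation is global, and
\[
\sup_t\|(u,\partial u)(t)\|_{W^{N-1,\infty}}\lesssim\epsilon^c.
\]
\end{theorem}

For \eqref{model} we have $m=1$ and $g=I$, so the only condition is the positivity of $-\Delta+1+W$.

\begin{proof}
Let $p=\partial L/\partial u_t$, and let $H(x,u,\nabla u,p)$ be the Legendre transform of $L$. Set $w=(\la D\ra u,p)$ and
\[
Mw=(\la D\ra^{-1}w_1,\nabla\la D\ra^{-1}w_1,w_2)=(u,\nabla u,p).
\]
Then Hamilton's equations are \eqref{ham}, and $(i)$ holds. The spectral assumption and ellipticity give $(ii)$. Since $\tau_\pm=\pm(m^{-1}g^{jk}\xi_j\xi_k)^{1/2}$, we also have $(iii)$.
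\end{proof}

\subsection{The Euler--Poisson system}
The density $n$, the velocity $v$ and the electric force $E$ satisfy
\begin{equation}\label{EP}
n_t+\dv(nv)=0,\qquad v_t+v\cdot\nabla v+\nabla h(n)=E,\qquad E=\nabla\Delta^{-1}(n-n_b).
\end{equation}
Here $h'(n)=p'(n)/n$, and the pressure $p$ is smooth, with $p'>0$ and the normalization $p'(1)=1$. The ion density $n_b$ is positive, and $n_b-1$ is a Schwartz function.

There is an equilibrium $n=n_*$, $v=0$, determined by
\[
-\Delta h(n_*)+n_*=n_b.
\]
Indeed, $\inf n_b$ is a subsolution and $\sup n_b$ is a supersolution. The maximum principle bounds $|h(n_*)-h(1)|$ by $(c_0-\Delta)^{-1}|n_b-1|$ for some $c_0>0$, so $n_*-1$ is Schwartz by elliptic regularity. The speed of sound at equilibrium is $c_*=p'(n_*)^{1/2}$.

\begin{theorem}\label{EPthm}
Assume that the metric $c_*^{-2}dx^2$ is nontrapping. Let $\rho=n-n_*$. If $\operatorname{curl}v(0)=0$ and
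\[
\|(\rho,|D|^{-1}\rho,v)(0)\|_{\cZ^{2N}}=\epsilon
\]
is small enough, then the solution to \eqref{EP} is global, and
\[
\sup_t\|(\rho,v)(t)\|_{W^{N-1,\infty}}\lesssim\epsilon^c.
\]
\end{theorem}

For the isothermal law $p(n)=n$ we have $c_*=1$, so every such $n_b$ is allowed. For other laws it suffices that $x\cdot\nabla c_*<c_*$, since $x\cdot\xi$ then grows linearly along rays. The norm of the data is finite for all Schwartz $\rho(0)$ and $v(0)$, so neutrality is not required.

\begin{proof}
Let $R=\nabla|D|^{-1}$ and $w=(\la D\ra|D|^{-1}\rho,-|D|^{-1}\dv v)$. For irrotational $v$, and with $\tilde E=\nabla\Delta^{-1}\rho$, we have
\[
(\rho,\tilde E,v)=Mw:=(|D|\la D\ra^{-1}w_1,-R\la D\ra^{-1}w_1,Rw_2).
\]
Take
\[
H=\tfrac12(n_*+\rho)|v|^2+\int_0^\rho\big(h(n_*+s)-h(n_*)\big)ds+\tfrac12|\tilde E|^2.
\]
Then \eqref{ham} reads
\[
\rho_t=-\dv(nv),\qquad v_t=-\nabla\big(\tfrac12|v|^2+h(n)-h(n_*)\big)+\tilde E,
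\]
which is \eqref{EP}. Assumption $(i)$ is clear, and $(ii)$ holds because $H_{UU}(x,0)$ is uniformly positive. Finally $\Sigma=\operatorname{diag}(h'(n_*),n_*)$, so $\tau_\pm=\pm c_*|\xi|$.
\end{proof}

\subsection{The bootstrap}
It remains to prove Theorem~\ref{main}. The substitution $(t,w_2)\to(-t,-w_2)$ preserves our class of equations, so we consider only $t\ge0$. From here on we assume that on an interval $[0,t_*]$
\begin{equation}\label{boot}
\|w\|_{L^2}\le\epsilon^{\frac12},\qquad\|\la x\ra^{\frac35}w\|_{L^\infty}\le1,\qquad\|w\|_{W^{N,10}}\le1 .
\end{equation}
The first bound will be improved by energy conservation, and the second in Section~4. Sections~5 and~6 contain the linear theory at high frequency, which is used in Section~7 to improve the third.

The order of the constants matters. The letters $k$ and $C$ denote numbers of derivatives and exponents which may change from line to line, but \emph{do not depend on $N$}. Only finitely many occur, and $N$ is chosen after them. Implicit constants and $c>0$ may depend on $H$, $M$ and $N$, but not on $\epsilon$, $t_*$ or the frequency $\lambda$. We choose $\epsilon$ last.

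\section{Decay at spatial infinity}

We first record what follows from \eqref{boot} by interpolation.

\begin{lemma}\label{interp}
Let $m(D)$ be a Mikhlin multiplier. If $N$ is large in terms of $k,p,s$, then
\begin{align}
\|m(D)(w,w_t)\|_{W^{k,p}_s}&\lesssim\epsilon^c, &&2<p\le\infty,\quad0\le s<\tfrac35(1-\tfrac2p),\label{int1}\\
\|m(D)\cN\|_{W^{k,p}_s}&\lesssim\epsilon^c, &&1<p\le\infty,\quad0\le s<\tfrac65(1-\tfrac1p).\label{int2}
\end{align}
\end{lemma}

\begin{proof}
Let $a_j$ be the $L^2$ norm of $w$ on the unit cube centered at $j\in\mathbb Z^3$. Then $\sum a_j^2\le\epsilon$ and $a_j\lesssim\la j\ra^{-3/5}$. Interpolating between $L^2$ and $H^N$ on this cube gives
\[
|\partial^\alpha w|\lesssim a_j^\gamma,\qquad|\alpha|\le k,\quad\gamma=1-(k+2)/N.
\]
For finite $p$ and large $N$ we have $sp\le\frac35(\gamma p-2)$. Hence
\[
\|w\|_{W^{k,p}_s}^p\lesssim\sum\la j\ra^{sp}a_j^{\gamma p}\lesssim\epsilon.
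\]
By \eqref{Ap} the same holds for $m(D)w$, and in particular for $U$. The case $p=\infty$ follows from that of large $p$ by Sobolev embedding. Since $\Phi$ is quadratic in $U$, up to a rapidly decaying term which vanishes at $U=0$, H\"older's inequality and \eqref{Ap} give \eqref{int2}. The equation then gives the bound for $w_t$.
\end{proof}

Next we recall Shatah's normal form. For signs $\sigma,\iota,\iota'$, let $\fb_{\sigma\iota\iota'}$ be the bilinear multiplier with symbol
\[
\frac{\Phi_2(\cdot,\cdot)}{i(\iota\la\xi\ra+\iota'\la\eta\ra-\sigma\la\xi+\eta\ra)}.
\]
The denominator has modulus $\gtrsim(\la\xi\ra+\la\eta\ra)^{-1}$, and its derivatives are bounded. After division by $\la\xi\ra^{20}\la\eta\ra^{20}$ the symbol therefore has a kernel which is $O(\la\cdot\ra^{-11})$ on $\R^6$. Consequently, for $\frac1p=\frac1{p_1}+\frac1{p_2}\le1$ and $0\le s_1,s_2\le2$,
\begin{equation}\label{holder}
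\|\fb_{\sigma\iota\iota'}(f,g)\|_{W^{k,p}_{s_1+s_2}}\lesssim\|f\|_{W^{k+20,p_1}_{s_1}}\|g\|_{W^{k+20,p_2}_{s_2}}.
\end{equation}
The symmetric bilinear operator
\[
\cB(f,g)=\sum_{\sigma,\iota,\iota'}\Pi_\sigma\cD\,\fb_{\sigma\iota\iota'}(M\Pi_\iota f,M\Pi_{\iota'}g)
\]
satisfies
\begin{equation}\label{nf}
(\partial_t-\cA)\cB(f,f)=\cD\Phi_2(Mf,Mf)+2\cB(f,(\partial_t-\cA)f).
\end{equation}

For a source which is merely bounded in time, dispersion alone gives at best the rate $|x|^{-1/2}$. To go beyond this we use that the field of a localized source varies slowly in the angle. It thus cannot be large at one point without carrying a large energy.

\begin{proposition}\label{decay}
Under \eqref{boot} we have $|w(t,x)|\lesssim\la x\ra^{-0.63}$.
\end{proposition}

\begin{proof}
Let $\tilde w=w-\cB(w,w)$. By \eqref{nf},
\[
(\partial_t-\cA)\tilde w=G:=\sum_\sigma\Pi_\sigma\cD G_\sigma,\qquad
G_\sigma=\Phi_3(x,U)-2\sum_{\iota,\iota'}\fb_{\sigma\iota\iota'}(M\Pi_\iota w,M\Pi_{\iota'}\cN).
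\]
Use \eqref{holder}, with the exponent $3p$ in \eqref{int1} and $3p/2$ in \eqref{int2}. This bounds $G_\sigma$ in $W^{k,p}_s$ for $s<\frac35(3-\frac2p)$. In particular,
\begin{equation}\label{Gbd}
\|G_\sigma\|_{W^{k,10/9}_{0.7}}+\|G_\sigma\|_{W^{k,100/99}_{1/2}}\lesssim1.
\end{equation}
In the same way, using large $p$ and Sobolev embedding, $|\cB(w,w)|\lesssim\la x\ra^{-1}$.

The forms $\fb_{\sigma\iota\iota'}$ commute with rotations, and $[\Omega,M]$ is a Mikhlin multiplier. Hence $\|\tilde w(0)\|_{\cZ^4}\lesssim1$, and \eqref{radial} gives $|S(t)\tilde w(0)|\lesssim\la x\ra^{-1}$.

Fix $t$ and $r\ge4$. On the sphere $|x|=r$ we have shown that $w=I_1+I_2+O(r^{-1})$, where $I_1$ and $I_2$ are the parts of $\int_0^tS(\tau)G(t-\tau)\,d\tau$ with $\tau\le r/4$, respectively $\tau>r/4$.

\smallskip
\emph{The recent past.} Split $G_\sigma$ with a cutoff which equals $1$ on $B(x,r/2)$ and is supported in $B(x,3r/4)$. The part near $x$ contributes $O(r^{-0.7})$ to $I_1(x)$, by \eqref{Gbd}, \eqref{disp} with $q=10$, and Sobolev embedding.

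For the other part, consider the kernel of $S(\tau)\Pi_\sigma\cD$ at a point $y$ with $|y|\ge\max(1,2\tau)$. The phase $y\xi\pm\tau\la\xi\ra$ has gradient at least $|y|/2$. Integrating by parts on dyadic shells, we bound the kernel by
\[
\sum_{j\in\mathbb Z}2^{3j}\la2^j\ra\la2^j|y|\ra^{-5}\lesssim|y|^{-3}.
\]
Its $L^{10}$ norm on $|y|\ge r/2$ is $O(r^{-2.7})$, so this part contributes $O(r^{-1.7})$. Thus $|I_1|\lesssim r^{-0.7}$ on the sphere.

\smallskip
\emph{The distant past.} Let $O$ be a rotation by an angle at most $\alpha\le1$, and let $p=100/99$. Using the mean value theorem for $|x|\le\alpha^{-1}$ and the weight for $|x|>\alpha^{-1}$, we get
\[
\|G_\sigma\circ O-G_\sigma\|_{W^{k,p}}\lesssim\alpha^{\frac12}\|G_\sigma\|_{W^{k+1,p}_{1/2}}.
\]
Rotating the symbol $M$ changes it by $\alpha$ times a Mikhlin multiplier. Hence also $\|G\circ O-G\|_{W^{k,p}}\lesssim\alpha^{1/2}$. By \eqref{disp} with $q=100$ and Sobolev embedding,
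\[
\|I_2\circ O-I_2\|_{L^\infty}\lesssim\alpha^{\frac12}\int_{r/4}^\infty\tau^{-1.47}d\tau\lesssim\alpha^{\frac12}r^{-0.47}.
\]

\smallskip
\emph{Averaging.} Take $\alpha=r^{-1/3}$. On a cap of the sphere with angular radius $\alpha$, the oscillation of $w$ is then $O(r^{-0.63})$. The cap has area comparable to $r^{4/3}$. We use the trace inequality $\|w\|_{L^p(|x|=r)}\lesssim\|w\|_{W^{1,p}}$ and \eqref{int1}, now with $p=2.1$. They bound the average of $|w|$ over the cap by a multiple of $r^{-4/(3p)}\le r^{-0.63}$.
\end{proof}

\section{Local energy decay at high frequency}

\subsection{The linear operator}
Fix a large frequency $\lambda$, and set
\[
\mu=\lambda^{\frac9{10}},\qquad\nu=\lambda^{\frac{19}{20}},\qquad
\Lambda(\xi)=\Big(\frac{|\xi|}\lambda+\frac\lambda{|\xi|}\Big)^{-40N},\qquad\ell=\frac{11}{20},\qquad\delta=\epsilon^c+\mu^{-1}.
\]
We have $|\partial^\alpha\Lambda|\lesssim|\xi|^{-|\alpha|}\Lambda$, uniformly in $\lambda$. The coefficient in our linear equation is the real symmetric matrix
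\[
\Gamma=P_{\le\mu}\Phi'(x,U)=\Gamma_0+\Gamma_1+\Gamma_2,\qquad\Gamma_0=\Phi'(x,0),\quad\Gamma_1=2\Phi_2(P_{\le\mu}U,\cdot).
\]
We also write $U=U^++U^-$, where
\begin{equation}\label{Upm}
U^\pm=M\Pi_\pm w,\qquad(\partial_t\mp i\la D\ra)U^\pm=\cN^\pm:=M\Pi_\pm\cN.
\end{equation}
The matrix $\Gamma_0$ is Schwartz, and
\[
\Gamma_2=P_{\le\mu}\big(\Phi_3'(x,U)-\Phi_3'(x,0)\big)-P_{>\mu}\Gamma_0.
\]
Hence Lemma~\ref{interp} gives
\begin{equation}\label{coef}
\|(U^\pm,\partial_tU^\pm)\|_{W^{k,\infty}_\ell\cap L^{5/2}}
+\|(\cN^\pm,\Gamma_2,\partial_t\Gamma_2)\|_{W^{k,\infty}_{2\ell}\cap L^{5/4}}\lesssim\delta.
\end{equation}

Let $\theta(\eta,\xi)=\varphi(10\eta/|\xi|)(1-\varphi(\xi/10))$. For a $d\times d$ matrix $X$ put
\[
\mathfrak m(\eta,\xi)[X]=\theta(\eta,\xi)\frac{\Lambda(\xi+\eta)}{\Lambda(\xi)}\,\cD(\xi+\eta)XM(\xi).
\]
Let $V$ be the operator with Kohn--Nirenberg symbol $\int e^{ix\eta}\mathfrak m(\eta,\xi)[\hat\Gamma(\eta)]\,d\eta$. Define $V_j$ in the same way from $\Gamma_j$, so that $V=V_0+V_1+V_2$. We say that $y$ has \emph{high frequency} if $\hat y$ is supported in $|\xi|\ge20\mu$. For such functions
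\begin{equation}\label{Vform}
Vy=\Lambda(D)\cD\,\Gamma M\Lambda(D)^{-1}y.
\end{equation}
The aim of this section is the following estimate for $P=\partial_t-\cA-V$.

\begin{proposition}\label{LED}
Let $\lambda$ be large and $\epsilon$ small. For high frequency $y\in C^1([0,t_0];L^2)$, $t_0\le t_*$, we have
\[
\|y\|_{L^\infty L^2}+\|\la x\ra^{-\ell}y\|_{L^2L^2}\lesssim\|y(0)\|_{L^2}+\|\la x\ra^{\ell}Py\|_{L^2L^2}.
\]
\end{proposition}

The part $V_0$ is large but localized, and is handled by nontrapping. The part $V_2$ is small and has the integrable decay $\la x\ra^{-2\ell}$. The part $V_1$ decays only like $\la x\ra^{-\ell}$, and has to be cancelled.

Let $S^{m,l}$ be the class of symbols with
\[
|\partial_x^\alpha\partial_\xi^\beta a|\lesssim\la x\ra^{-l}\la\xi\ra^{m-|\beta|},
\]
and let $\Psi^{m,l}$ be the corresponding operators. The index $l=\infty$ stands for all $l$. We use the calculus of \cite[\S18.5--18.6]{Ho}. Both indices add under composition. Products, adjoints and changes of quantization are given by the leading symbols, up to errors of one order less with the same weight. Operators in $\Psi^{0,l}$ map $\la x\ra^sL^2$ to $\la x\ra^{s-l}L^2$. We write $\Op$ for the Weyl quantization, and symbols which are singular at $\xi=0$ are tacitly cut off to $|\xi|\ge1$.

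We perform a fixed number of such operations. So for symbols depending on $w$ only a fixed number of seminorms is needed, and membership in $\delta S^{m,l}$ refers to those. They are estimated as follows. Suppose that
\begin{equation}\label{symb}
|\partial_\eta^\alpha\partial_\xi^\beta n(\eta,\xi)|\lesssim\la\xi\ra^{m-|\beta|}\la\eta\ra^{C_{\alpha\beta}}.
\end{equation}
Then each $S^{m,l}$ seminorm of $\int e^{ix\eta}n(\eta,\xi)\hat f(\eta)\,d\eta$ is bounded by $\|f\|_{W^{k,\infty}_l}$. Indeed, for large even $k$ the kernel of $\la\eta\ra^{-k}n$ is integrable against the weight. The number $k$ depends only on the seminorm, on $l$ and on the $C_{\alpha\beta}$. In our applications $N$ affects only the implicit constants in \eqref{symb}, so $k$ is independent of $N$.

In particular, expanding $\mathfrak m$ at $\eta=0$ and setting $a_j=\la\xi\ra JM_0^*\Gamma_jM_0$, we find
\begin{equation}\label{Vj}
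V_0-\Op(a_0)\in\Psi^{0,\infty},\quad V_1-\Op(a_1)\in\delta\Psi^{0,\ell},\quad V_2-\Op(a_2)\in\delta\Psi^{0,2\ell}.
\end{equation}
Note also that on high frequency functions an operator $X\in\Psi^{-1,l}$ coincides with $XP_{>\mu}\in\delta\Psi^{0,l}$.

\subsection{The background multiplier}

\begin{lemma}\label{background}
There are time independent self-adjoint operators $Q_0$ and
\[
Q_\infty=\sum_\pm\Op(q_\pm)\Pi_\pm
\]
in $\Psi^{0,0}$, with $q_\pm$ scalar, which have the following properties.
\begin{enumerate}
\item[a)] $Q_0-Q_\infty\in\Psi^{0,\infty}$ and $[\cA,Q_\infty]\in\Psi^{0,1}$.
\item[b)] $Q_0$ has a principal symbol $q_0$ with $q_0(\la\xi\ra J+a_0)+\adj=0$.
\item[c)] For large $\lambda$ and high frequency $y$ we have $(Q_0y,y)\approx\|y\|_{L^2}^2$ and
\[
-\operatorname{Re}\big(Q_0(\cA+V_0)y,y\big)\gtrsim\|\la x\ra^{-\ell}y\|_{L^2}^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
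We begin with Doi's escape function for $\tau=\tau_\pm$. Write $\{\tau,\cdot\}$ for the derivative along the Hamilton flow. Choose $R$ so that
\[
\{\tau,\pm x\cdot\xi/|\xi|\}\ge\tfrac12,\qquad\{\tau,\{\tau,|x|^2\}\}>0\qquad\text{for }|x|\ge R.
\]
A trajectory which moves outward in this region never returns. Together with $(iii)$ and compactness, this shows that
\[
s_0(x,\xi)=-\int_0^\infty\varphi(x(t)/R)\,dt
\]
is smooth and bounded. It is homogeneous of degree zero in $\xi$, and $\{\tau,s_0\}=\varphi(x/R)$. Taking first $K_1$ and then $R_1$ large, we obtain
\[
\{\tau,s\}\ge\tfrac14,\qquad s=\pm x\cdot\xi/|\xi|+K_1\varphi(x/R_1)s_0.
\]
Let $\chi_1,\chi_2$ be smooth, odd, nondecreasing, and constant on $[2,\infty)$. Require that $\chi_1'>0$ on $[-1,1]$, that $\chi_2=0$ on $[0,\frac12]$, and that $\chi_2(1)>0$. Set
\[
\psi_\pm=\chi_1\Big(\frac s{c_1\la x\ra}\Big)+\chi_2\Big(\frac s{c_1\la x\ra}\Big)\big(2-\la s\ra^{1-2\ell}\big).
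\]
If $c_1$ is small, then $\{\tau,s/\la x\ra\}\gtrsim\la x\ra^{-1}$ where $|s|\le2c_1\la x\ra$. Hence all three terms in $\{\tau,\psi_\pm\}$ are nonnegative. Use the first when $|s|\le c_1\la x\ra$ and the last otherwise. Since $|s|\approx\la x\ra$ where the factor $\chi_2$ is nonzero, we get
\begin{equation}\label{escape}
\{\tau_\pm,\psi_\pm\}\gtrsim\la x\ra^{-2\ell},\qquad|\partial_x^\alpha\partial_\xi^\beta\psi_\pm|\lesssim\la x\ra^{-|\alpha|}|\xi|^{-|\beta|}.
\end{equation}

Next we decouple the system. The matrix $\la\xi\ra J+a_0=\la\xi\ra J\Sigma$ has eigenvalues $ip_\pm$, where $p_\pm=\la\xi\ra\tau_\pm/|\xi|$. Let $\pi^0_\pm$ be its eigenprojections. An eigenvector $e_\pm$ satisfies
\[
\la\xi\ra\,e_\pm^*\Sigma e_\pm=p_\pm\big(|\Pi_+e_\pm|^2-|\Pi_-e_\pm|^2\big),
\]
so $\Pi_\pm e_\pm\ne0$. Therefore $T_0=\Pi_+\pi^0_++\Pi_-\pi^0_-$ is invertible. It lies in $I+S^{0,\infty}$ and conjugates $\la\xi\ra J\Sigma$ to $\sum ip_\pm\Pi_\pm$.

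After quantization there is an error in $\Psi^{0,\infty}$. Its off-diagonal part is removed by a further conjugation with an element of $I+\Psi^{-1,\infty}$, obtained by dividing that part by $\pm i(p_+-p_-)$. We arrive at an elliptic $T\in I+\Psi^{0,\infty}$ and scalar symbols $r_\pm\in S^{0,\infty}$ with
\[
T(\cA+V_0)=L_dT\mod\Psi^{-1,\infty},\qquad L_d=\sum_\pm\Op(ip_\pm+r_\pm)\Pi_\pm.
\]

Now let $q_\pm=e^{\kappa\psi_\pm}$ and $Q_0=T^*Q_\infty T$. Parts a) and b) are clear, and the first claim in c) is G\aa rding's inequality. Modulo $S^{-1,2}$, the operator $Q_\infty L_d+\adj$ has the diagonal entries
\[
-q_\pm\Big(\kappa\frac{|\xi|}{\la\xi\ra}\{\tau_\pm,\psi_\pm\}-2\operatorname{Re}r_\pm\Big).
\]
For large $\kappa$ these are at most $-c\la x\ra^{-2\ell}$, by \eqref{escape}. They are symbols of weight $\la x\ra^{-1}$ for the metric $\la x\ra^{-2}dx^2+\la\xi\ra^{-2}d\xi^2$. The sharp G\aa rding inequality for this metric \cite[Theorem 18.6.7]{Ho} gives the corresponding operator inequality, with an error in $\Psi^{-1,2}$. Thus, for high frequency $y$,
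\[
2\operatorname{Re}\big(Q_0(\cA+V_0)y,y\big)\le-c\|\la x\ra^{-\ell}Ty\|_{L^2}^2+O(\mu^{-1})\|\la x\ra^{-\ell}y\|_{L^2}^2.
\]
A parametrix for $T$ shows that $\|\la x\ra^{-\ell}y\|_{L^2}\lesssim\|\la x\ra^{-\ell}Ty\|_{L^2}$, and c) follows.
\end{proof}

\subsection{The normal form correction}
Given a pair of complex conjugate functions $f^\pm$, let $B[f]$ be the operator with Kohn--Nirenberg symbol
\[
\sum_{\iota,\sigma,\sigma'}\int e^{ix\eta}\,
\frac{\Pi_\sigma\,\mathfrak m(\eta,\xi)[2\Phi_2(\widehat{f^\iota}(\eta),\cdot)]\,\Pi_{\sigma'}}{i(\iota\la\eta\ra+\sigma'\la\xi\ra-\sigma\la\xi+\eta\ra)}\,d\eta.
\]
Set $B=B[P_{\le\mu}U^\pm]$ and $B_1=B[P_{\le\mu}\cN^\pm]$. By \eqref{Upm} we have the exact identity
\begin{equation}\label{homol}
\partial_tB-[\cA,B]=V_1+B_1.
\end{equation}
The operator $B$ has order one, but its leading part is skew-adjoint.

\begin{lemma}\label{skew}
Let $0\le l\le2$ and $\|f^\pm\|_{W^{k,\infty}_l}\lesssim\delta$. Then there are real scalar symbols $b_\pm\in\delta S^{1,l}$ such that
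\[
B[f]-\sum_\pm i\Op(b_\pm)\Pi_\pm\in\delta\Psi^{0,l}.
\]
Hence, if $X\in\Psi^{0,l'}$ is self-adjoint and commutes with $\Pi_\pm$, then
\[
XB[f]+\adj\in\delta\Psi^{0,l+l'}.
\]
\end{lemma}

\begin{proof}
On the support of $\theta$ we have $|\eta|\le|\xi|/5$ and $|\xi|\ge10$. If $\sigma\ne\sigma'$, the denominator has size $|\xi|$, and \eqref{symb} holds with $m=0$.

If $\sigma=\sigma'$, the denominator has modulus at least $\la\eta\ra-|\eta|\ge(2\la\eta\ra)^{-1}$. Moreover $\la\xi+\eta\ra-\la\xi\ra$ satisfies \eqref{symb} with $m=0$, and differs from $\eta\cdot\xi/|\xi|$ by a term which satisfies it with $m=-1$. Modulo $\delta S^{0,l}$ this part of the symbol is therefore
\[
i\sigma\la\xi\ra\,\Pi_\sigma M_0^*\Theta_\sigma M_0\Pi_\sigma,\qquad
\Theta_\sigma=\sum_\iota\int e^{ix\eta}\frac{2\Phi_2(\widehat{f^\iota}(\eta),\cdot)}{i(\iota\la\eta\ra-\sigma\eta\cdot\xi/|\xi|)}\,d\eta.
\]
The matrix $\Theta_\sigma$ is symmetric, and the substitution $(\iota,\eta)\to(-\iota,-\eta)$ shows that it is real. Since $\Pi_\sigma$ has rank one, the first claim follows. In the second, the symbols of order one cancel.
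\end{proof}

\begin{proof}[Proof of Proposition~\ref{LED}]
For self-adjoint $Q$ write
\[
\dot Q=\partial_tQ+Q(\cA+V)+(\cA+V)^*Q,
\]
so that
\begin{equation}\label{flux}
\frac d{dt}(Qy,y)=(\dot Qy,y)+2\operatorname{Re}(QPy,y).
\end{equation}
We will find $Q\in Q_0+\delta\Psi^{0,0}$ such that
\begin{equation}\label{goal}
\dot Q=\big(Q_0(\cA+V_0)+\adj\big)\mod\delta\Psi^{0,2\ell}.
\end{equation}
For small $\delta$ the proposition then follows by integrating \eqref{flux} and using Lemma~\ref{background}~c).

The first correction is
\[
Q_1=-(Q_\infty B+\adj).
\]
By Lemma~\ref{skew} and \eqref{coef}, both $Q_1$ and $\partial_tQ_1$ lie in $\delta\Psi^{0,\ell}$. The derivation $\partial_t-[\cA,\cdot]$ commutes with taking adjoints, so \eqref{homol} gives
\[
\partial_tQ_1-[\cA,Q_1]=-\big(Q_\infty V_1+Q_\infty B_1-[\cA,Q_\infty]B+\adj\big).
\]
We apply Lemma~\ref{skew} to the second and third terms. As $1+\ell\ge2\ell$, we obtain
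\begin{equation}\label{Q1}
\partial_tQ_1+\big(Q_1\cA+Q_\infty V_1+\adj\big)\in\delta\Psi^{0,2\ell}.
\end{equation}
Thus $Q_0+Q_1$ satisfies \eqref{goal}, except for the term
\begin{equation}\label{left}
(Q_0-Q_\infty)V_1+Q_0V_2+Q_1V+\adj\ \in\delta\Psi^{1,2\ell}.
\end{equation}
This has enough decay, but its order is too high.

To remove it, let $q_\infty=\sum q_\pm\Pi_\pm$, and let $q_1$ be the Weyl symbol of $Q_1$. By \eqref{Q1},
\begin{equation}\label{q1}
q_1\la\xi\ra J+q_\infty a_1+\adj\in\delta S^{0,\ell}.
\end{equation}
The diagonal blocks of this matrix with respect to $\Pi_\pm$ vanish identically, because $\Pi_\pm a_1\Pi_\pm$ is skew-Hermitian. The off-diagonal blocks of $q_1$ enter multiplied by $\mp2i\la\xi\ra$. Changing them by an element of $\delta S^{-1,\ell}$, we can make \eqref{q1} vanish. They are then explicit linear expressions in $a_1$, so we still have $q_1,\partial_tq_1\in\delta S^{0,\ell}$.

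Modulo $\delta\Psi^{0,2\ell}$, the operator \eqref{left} equals $\Op(e)$, where
\[
e=(q_0-q_\infty)a_1+q_0a_2+q_1(a_0+a_1+a_2)+\adj,\qquad e,\ \partial_te\in\delta S^{1,2\ell}.
\]
By Lemma~\ref{background}~b) and our choice of $q_1$, we also have
\[
e=(q_0+q_1)A+\adj,\qquad A=\la\xi\ra J(I+M_0^*\Gamma M_0).
\]
The matrix $I+M_0^*\Gamma M_0$ is Hermitian and close to $\Sigma$. Hence $A$ has imaginary eigenvalues $i\tilde p_\pm$ with $\pm\tilde p_\pm\approx\la\xi\ra$. Its eigenprojections $\pi_\pm$ lie in $S^{0,0}$, as do their time derivatives. The last formula for $e$ shows that $\pi_\pm^*e\pi_\pm=0$. Therefore the Hermitian symbol
\[
q_2=-\sum_{\sigma\ne\sigma'}\frac{\pi_\sigma^*e\,\pi_{\sigma'}}{i(\tilde p_{\sigma'}-\tilde p_\sigma)}
\]
solves $q_2A+A^*q_2=-e$, and $q_2,\partial_tq_2\in\delta S^{0,2\ell}$. By \eqref{Vj}, the operator $Q_2=\Op(q_2)$ satisfies $\dot Q_2=-\Op(e)$ modulo $\delta\Psi^{0,2\ell}$. So $Q=Q_0+Q_1+Q_2$ satisfies \eqref{goal}.
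\end{proof}

\section{From local energy decay to uniform bounds}

Our source terms will be bounded in time, but not square integrable. In this section we show that this costs only a fixed power of $\lambda$. We use the spaces
\[
\cX=\la x\ra^{\ell}L^2+L^{10},\qquad\cY=\la x\ra^{-\ell}L^2\cap L^{10/9},\qquad\cY\subset L^2\subset\cX.
\]
By \eqref{homol}, the operator $P$ is intertwined with the free operator in both directions:
\begin{align}
(\partial_t-\cA)(1-B)&=(1-B)P+V_\flat,& V_\flat&=V-V_1-B_1-BV,\label{flat}\\
P(1+B)&=(1+B)(\partial_t-\cA)-V_\sharp,& V_\sharp&=V-V_1-B_1+VB.\label{sharp}
\end{align}
Each of $V$, $V_1$, $B$, $B_1$ enlarges Fourier supports by at most $2\mu$.

\begin{lemma}\label{lossy}
On functions with Fourier support in $|\xi|\le\lambda^3$ we have
\[
\|B\|_{\cX\to L^2}+\|B\|_{L^2\to\cY}+\|V_\flat\|_{\cX\to\cY}+\|V_\sharp\|_{\cX\to\cY}\lesssim\lambda^C.
\]
\end{lemma}

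\begin{proof}
By H\"older's inequality, multiplication by $f\in\la x\ra^{-\ell}L^\infty\cap L^{5/2}$ maps $\cX$ to $L^2$ and $L^2$ to $\cY$. Applying this twice with $|f|^{1/2}$, we see that multiplication by $f\in\la x\ra^{-2\ell}L^\infty\cap L^{5/4}$ maps $\cX$ to $\cY$. By \eqref{coef}, the coefficients of $B$ and $V$ are of the first kind, and those of $V-V_1$ and $B_1$ are of the second kind.

Each of these four operators is a bilinear multiplier acting on the coefficient $f$ and the input $y$. We may cut off its symbol to $|\eta|,|\xi|\lesssim\lambda^3$. Its derivatives of order at most $11$ are then $O(\lambda^C)$. So the operator is a superposition of products $f(x-x')y(x-x'')$, with a kernel whose integral against $\la x'\ra^2\la x''\ra^2$ is $O(\lambda^C)$. The lemma follows.
\end{proof}

\begin{proposition}\label{uniform}
Let $\lambda$ be large and $\epsilon$ small. Suppose that $y\in C^1([0,t_0];L^2)$, $t_0\le t_*$, has Fourier support in $\nu/4\le|\xi|\le4\lambda^2$. Then
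\[
\|y(t_0)\|_{L^{10}}\lesssim\lambda^C\big(\|y(0)\|_\cY+\|Py\|_{L^\infty\cY}\big),
\]
with $C$ independent of $N$.
\end{proposition}

\begin{proof}
Let $g=Py$. For a parameter $T\ge1$ we introduce the weight
\[
\omega(t)=\Big(1+\frac{t_0-t}T\Big)^{-3/5},\qquad|\omega'|\le T^{-1}\omega,\qquad\|\omega\|_{L^2}\lesssim T^{1/2}.
\]
We cannot apply Proposition~\ref{LED} directly to $\omega y$, since the commutator term $\omega'y$ does not decay in space. We first solve this term away with the free flow. Set
\[
y_1=(1-B)y,\qquad y_2(t)=\int_0^tS(t-s)\,\omega'(s)y_1(s)\,ds,\qquad y_3=\omega y-(1+B)y_2.
\]
For large $\lambda$, all functions below have Fourier support in $20\mu\le|\xi|\le\lambda^3$. By \eqref{sharp},
\[
Py_3=\omega g+\omega'B^2y+V_\sharp y_2.
\]
Proposition~\ref{LED} and Lemma~\ref{lossy} now give
\begin{multline}\label{w1}
\|y_3\|_{L^\infty L^2}+\|\omega y\|_{L^2\cX}\\
\lesssim\|y(0)\|_{L^2}+\|\omega g\|_{L^2\cY}+\lambda^C\big(T^{-1}\|\omega y\|_{L^2\cX}+\|y_2\|_{L^2L^{10}}\big).
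\end{multline}

To estimate $y_2$ we use \eqref{flat}. It gives $(\partial_t-\cA)y_1=F$, where
\begin{equation}\label{Fbd}
F=(1-B)g+V_\flat y,\qquad\|F\|_{L^{10/9}}\lesssim\lambda^C(\|g\|_\cY+\|y\|_\cX).
\end{equation}
Inserting Duhamel's formula for $y_1$ in the definition of $y_2$, we get
\begin{equation}\label{y2}
y_2(t)=(\omega(t)-\omega(0))S(t)y_1(0)+\int_0^t(\omega(t)-\omega(s))S(t-s)F(s)\,ds.
\end{equation}
In view of \eqref{disp}, we need to bound the kernel
\[
K(t,s)=\Big(\frac{\omega(t)}{\omega(s)}-1\Big)\la t-s\ra^{-6/5},\qquad0\le s\le t\le t_0.
\]
We claim that its norm on $L^2$ is $O(T^{-1/10})$. Let $a=T+t_0-t$ and $a'=T+t_0-s$, so that $T\le a\le a'$ and $\omega(t)/\omega(s)=(a'/a)^{3/5}$. If $a'\le2a$, then $t-s\le a$ and
\[
K\lesssim\Big(\frac{t-s}a\Big)^{1/10}\la t-s\ra^{-6/5}\le T^{-1/10}\la t-s\ra^{-11/10},
\]
so Young's inequality applies. If $a'>2a$, then $K\lesssim(aa')^{-3/5}$, which has Hilbert--Schmidt norm $O(T^{-1/5})$. This proves the claim. Hence
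\begin{equation}\label{w2}
\|y_2\|_{L^2L^{10}}\lesssim\lambda^C\big(\|y(0)\|_\cY+\|\omega g\|_{L^2\cY}+T^{-1/10}\|\omega y\|_{L^2\cX}\big).
\end{equation}

The norm $\|\omega y\|_{L^2\cX}$ is finite. If $T$ is a large fixed power of $\lambda$, we can absorb it in \eqref{w1} and \eqref{w2}, and obtain
\[
\|y_3\|_{L^\infty L^2}+\|\omega y\|_{L^2\cX}\lesssim\lambda^C\big(\|y(0)\|_\cY+\|g\|_{L^\infty\cY}\big).
\]
By \eqref{Fbd}, the same bound holds for $\|\omega F\|_{L^2L^{10/9}}$. The function
\[
\omega(s)^{-1}\la t_0-s\ra^{-6/5}\lesssim\la t_0-s\ra^{-3/5}
\]
is square integrable, so by \eqref{y2} the bound also holds for $\|y_2(t_0)\|_{L^{10}}$. Finally $y=y_3+(1+B)y_2$ at time $t_0$, and we conclude with Lemma~\ref{lossy} and Bernstein's inequality.
\end{proof}

\section{Proof of the main result}

\subsection{The gain of regularity}

\begin{proposition}\label{gain}
Under \eqref{boot}, if $\epsilon$ is small, then $\|w\|_{W^{N+1,10}}\lesssim1$ on $[0,t_*]$.
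\end{proposition}

\begin{proof}
Fix a large $\lambda$. We call a quantity \emph{negligible} if it is
\[
O(\lambda^C\mu^{-6N/5})=O(\lambda^{C-1.08N}).
\]
We will show that $\|P_\lambda w\|_{L^{10}}$ is negligible. Since $C$ does not depend on $N$, for large $N$ this bound is $O(\lambda^{-N-2})$, which suffices.

Write $w_h=P_{>\mu}w$, $U_h=Mw_h$ and $U_l=U-U_h$. By H\"older's inequality and \eqref{boot}, for every $\lambda'\ge1$ we have
\[
\|P_{\lambda'}w\|_{L^{5/2}}\le\|P_{\lambda'}w\|_{L^2}^{3/4}\|P_{\lambda'}w\|_{L^{10}}^{1/4}\lesssim(\lambda')^{-N/4}.
\]
Thus $w$ and $U$ are bounded in $W^{N/5,5/2}\cap W^{N/5,\infty}$. Both $\Phi$ and $\Phi_3'$ vanish to second order at $U=0$, up to rapidly decaying terms. By the chain rule, $\Phi(x,U)$ and $\Phi_3'(x,U)$ are bounded in $W^{N/5,5/4}$. Hence
\begin{equation}\label{high}
\begin{gathered}
\|w_h\|_{W^{k,10}}\lesssim\lambda^C\mu^{-N},\\
\|w_h\|_{W^{k,5/2}}+\|P_{>\mu}\cN\|_{W^{k,5/4}}+\|P_{>\mu}\Phi_3'(x,U)\|_{L^{5/4}}\lesssim\lambda^C\mu^{-N/5}.
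\end{gathered}
\end{equation}

\smallskip
\emph{The localized equation.} Let $\zeta=P_{\le\lambda^2}-P_{\le\nu/2}$ and $z=\Lambda(D)\zeta w$. The operator $P_\lambda\Lambda(D)^{-1}$ is bounded on $L^{10}$ uniformly in $\lambda$, so it is enough to prove that $\|z\|_{L^{10}}$ is negligible. By \eqref{eq} and \eqref{Vform},
\[
Pz=g:=\Lambda\cD\zeta\big(\Phi(x,U)-\Gamma U_h\big)+\Lambda\cD[\zeta,\Gamma]U_h.
\]
Since $\Gamma=2\Phi_2(U_l,\cdot)+P_{\le\mu}\Phi_3'(x,U)$, we have
\begin{align*}
\Phi(x,U)-\Gamma U_h={}&\Phi_2(U_h,U_h)+\Phi_2(U_l,U_l)+\Phi_3(x,U_l)\\
&+\big(\Phi_3(x,U)-\Phi_3(x,U_l)-\Phi_3'(x,U)U_h\big)+\big(P_{>\mu}\Phi_3'(x,U)\big)U_h.
\end{align*}
Let $g_2=\Lambda\cD\zeta\Phi_2(U_h,U_h)$ be the contribution of the first term. We claim that $g-g_2$ is negligible in $L^{10/9}$, and check the terms in turn.

The term $\Phi_2(U_l,U_l)$ is annihilated by $\zeta$. For the next one, Bernstein's inequality and the bounds for $U$ in $L^{10/3}\cap L^\infty$ give
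\[
\|\Phi_3(x,U_l)\|_{W^{j,10/9}}\lesssim_j\mu^j\quad\text{for all }j.
\]
After applying $\zeta$ it is $O((\mu/\nu)^j)$ in $L^{10/9}$, which is negligible for large $j$.

The Taylor remainder is bounded pointwise by a multiple of $(|U|+|U_l|+\la x\ra^{-10})|U_h|^2$. The first factor is bounded in $L^{5/2}$, so the $L^{10/9}$ norm is $\lesssim\|U_h\|_{L^{5/2}}\|U_h\|_{L^{10}}$. This is negligible by \eqref{high}. So is the last term, which we estimate in $L^{5/4}\times L^{10}$.

Finally, $[\zeta,\Gamma]U_h$ is bounded in $L^{10/9}$, because $\Gamma$ and $U$ are bounded in $L^{20/9}$. Its Fourier support lies where $|\xi|\approx\nu$ or $|\xi|\approx\lambda^2$, and there $\Lambda\lesssim\lambda^{-2N}$. The claim is proved. By Bernstein's inequality and \eqref{high}, the whole of $g$ is negligible in $L^2$.

\smallskip
\emph{The free solution.} Let $f$ solve
\[
(\partial_t-\cA)f=g,\qquad f(0)=z(0).
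\]
We show that $f$ is negligible in $L^\infty L^{10}$. For the contribution of the data this follows from Bernstein's inequality, since $\|z(0)\|_{L^2}\lesssim\nu^{-2N}$. For $g-g_2$ it follows from \eqref{disp} with $q=10$. For $g_2$ we use \eqref{nf} to write
\[
g_2=(\partial_t-\cA)\Lambda\zeta\cB(w_h,w_h)-2\Lambda\zeta\cB(w_h,P_{>\mu}\cN).
\]
By \eqref{holder} and \eqref{high}, the function $\cB(w_h,w_h)$ is negligible in $L^2$, and $\cB(w_h,P_{>\mu}\cN)$ is negligible in $L^{10/9}$. The first contributes only boundary terms to Duhamel's formula, and these are estimated by Bernstein's inequality. The second is again covered by \eqref{disp}.

\smallskip
\emph{The remainder.} Let $y=z-(1+B)f$. It has the Fourier support required in Proposition~\ref{uniform}. By \eqref{sharp},
\[
Py=V_\sharp f-Bg,\qquad y(0)=-Bz(0).
\]
By Lemma~\ref{lossy}, both are negligible in $\cY$, uniformly in time. Proposition~\ref{uniform} shows that $y$ is negligible in $L^\infty L^{10}$. The same is true of $(1+B)f$, and therefore of $z$.
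\end{proof}

\subsection{Closing the bootstrap}
Assume \eqref{boot} on $[0,t_*]$. By Lemma~\ref{interp}, both $w$ and $U$ are $O(\epsilon^c)$ in $L^\infty$. By $(ii)$, the energy is then comparable to $\|w\|_{L^2}^2$, and its conservation gives
\[
\|w\|_{L^2}\lesssim\epsilon.
\]
Interpolating Proposition~\ref{decay} with the $L^\infty$ bound, and Proposition~\ref{gain} with the $L^{10}$ bound in \eqref{int1}, we obtain
\[
\|\la x\ra^{\frac35}w\|_{L^\infty}+\|w\|_{W^{N,10}}\lesssim\epsilon^c.
\]
For small $\epsilon$ these estimates improve all three bounds in \eqref{boot} by a factor of two, independently of $t_*$.

By \eqref{radial} and Sobolev embedding, the three norms in \eqref{boot} are continuous in time and are $O(\epsilon)$ initially. Hence \eqref{boot} holds on the whole interval of existence. In particular $\|w\|_{W^{3,10}}$ stays below $\delta_0$, and the solution is global. The remaining bound for $U$ in \eqref{mainbd} is a case of \eqref{int1}. This proves Theorem~\ref{main}. \qed

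\begin{thebibliography}{99}

\bibitem{BC} D. Bambusi and S. Cuccagna, \emph{On dispersion of small energy solutions of the nonlinear Klein Gordon equation with a potential}, Amer. J. Math. 133 (2011).

\bibitem{Bo} J.-M. Bony, \emph{Calcul symbolique et propagation des singularit\'es pour les \'equations aux d\'eriv\'ees partielles non lin\'eaires}, Ann. Sci. \'Ecole Norm. Sup. 14 (1981).

\bibitem{Br} P. Brenner, \emph{On scattering and everywhere defined scattering operators for nonlinear Klein--Gordon equations}, J. Differential Equations 56 (1985).

\bibitem{CDKP} G. Chen, G. Y. Diebou, A. Kairzhan and F. Pusateri, \emph{Global dynamics for the 1d quartic Klein--Gordon equation with an internal mode}, arXiv:2610.06456.

\bibitem{Doi} S. Doi, \emph{Remarks on the Cauchy problem for Schr\"odinger-type equations}, Comm. Partial Differential Equations 21 (1996).

\bibitem{GMP} P. Germain, N. Masmoudi and B. Pausader, \emph{Nonneutral global solutions for the electron Euler--Poisson system in three dimensions}, SIAM J. Math. Anal. 45 (2013).

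\bibitem{Guo} Y. Guo, \emph{Smooth irrotational flows in the large to the Euler--Poisson system in $\R^{3+1}$}, Comm. Math. Phys. 195 (1998).

\bibitem{GHZ} Y. Guo, L. Han and J. Zhang, \emph{Absence of shocks for one dimensional Euler--Poisson system}, Arch. Ration. Mech. Anal. 223 (2017).

\bibitem{GS} Y. Guo and W. Strauss, \emph{Stability of semiconductor states with insulating and contact boundary conditions}, Arch. Ration. Mech. Anal. 179 (2006).

\bibitem{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem{HITW} J. Hunter, M. Ifrim, D. Tataru and T. K. Wong, \emph{Long time solutions for a Burgers--Hilbert equation via a modified energy method}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem{IP} A. Ionescu and B. Pausader, \emph{The Euler--Poisson system in 2D: global stability of the constant equilibrium solution}, Int. Math. Res. Not. (2013).

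\bibitem{Ja} S. Jaffard, \emph{Propri\'et\'es des matrices ``bien localis\'ees'' pr\`es de leur diagonale et quelques applications}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 7 (1990).

\bibitem{Kl} S. Klainerman, \emph{Global existence of small amplitude solutions to nonlinear Klein--Gordon equations in four space-time dimensions}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{LP1} T. L\'eger and F. Pusateri, \emph{Internal modes and radiation damping for quadratic Klein--Gordon in 3D}, arXiv:2112.13163.

\bibitem{LP2} T. L\'eger and F. Pusateri, \emph{Internal mode-induced growth in 3d nonlinear Klein--Gordon equations}, arXiv:2203.05694.

\bibitem{LW} D. Li and Y. Wu, \emph{The Cauchy problem for the two dimensional Euler--Poisson system}, J. Eur. Math. Soc. 16 (2014).

\bibitem{MST} J. Metcalfe, J. Sterbenz and D. Tataru, \emph{Local energy decay for scalar fields on time dependent non-trapping backgrounds}, Amer. J. Math. 142 (2020).

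\bibitem{Me} G. M\'etivier, \emph{Para-differential calculus and applications to the Cauchy problem for nonlinear systems}, Edizioni della Normale, Pisa, 2008.

\bibitem{RS} I. Rodnianski and W. Schlag, \emph{Time decay for solutions of Schr\"odinger equations with rough and time-dependent potentials}, Invent. Math. 155 (2004).

\bibitem{Sh} J. Shatah, \emph{Normal forms and quadratic nonlinear Klein--Gordon equations}, Comm. Pure Appl. Math. 38 (1985).

\bibitem{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999).

\bibitem{St} E. M. Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.

\bibitem{Ta} M. E. Taylor, \emph{Reflection of singularities of solutions to systems of differential equations}, Comm. Pure Appl. Math. 28 (1975).

\end{thebibliography}

\end{document}
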